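\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\newcommand{\canset}{\mathcal{T}^\text{can}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Canonical thresholds]{Canonical thresholds in bounded embedding dimension}
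\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $X$ be a quotient of a Gorenstein singularity $V$ by a finite group acting freely in codimension one, and let $S$ be a divisor on $X$ which becomes Cartier on $V$. We prove that the canonical thresholds of such pairs $(X,S)$ satisfy the ascending chain condition as soon as the embedding dimension of $V$ is bounded. This holds in every dimension, with no restriction on the group or on the equations of $V$ and $S$. We prove the same for minimal log discrepancies not exceeding $1$.
\end{abstract}
\maketitle

\section{Introduction}
We work over $\C$. Consider a germ $P\in X$ of a variety with canonical singularities and an effective $\Q$-Cartier Weil divisor $S$ through $P$.
\begin{definition}
The \emph{canonical threshold} $\ct_P(X,S)$ is the largest $c$ for which $(X,cS)$ is canonical near $P$. The thresholds with $\dim X=n$ form the set $\canset_n$.
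\end{definition}
\begin{conjecture}[\cite{BS}, \cite{Ste}]\label{C:can}
The ascending chain condition (ACC) holds for $\canset_n$.
\end{conjecture}

D.~A. Stepanov \cite{Ste} proved ACC for the thresholds on smooth threefolds. J.-J. Chen \cite{Chen} and J. Han, J. Liu and Y. Luo \cite{HLL} settled the case $n=3$, and the set $\canset_3$ was determined in \cite{CCW}. These proofs rest on the classification of 3-dimensional divisorial contractions.

Conjecture~\ref{C:can} would follow from Shokurov's ACC conjecture for minimal log discrepancies \cite{BS}. That conjecture is known for smooth threefolds \cite{Kaw}. In arbitrary dimension it is known, among other cases, for quotient singularities without boundary \cite{NS}, for a fixed index and a finite set of coefficients \cite{Nak}, and for exceptional singularities \cite{HLS}. The result closest to ours is due to Han, Liu and L. Qi \cite{HLQ}, who treat pairs whose local volume is bounded away from zero. That hypothesis restricts the divisor as well as the variety, and it bounds the index.

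Here we bound only the number of variables.
\begin{definition}
A germ $P\in X$ with effective Weil divisors $S_1,\dots,S_k$ through $P$, $k\ge0$, is \emph{of type $N$} if \'etale locally $X=V/G$, where
\begin{description}
\item[(i)] $0\in V$ is a normal germ of embedding dimension at most $N$;
\item[(ii)] $G$ is a finite group which fixes $0$ and acts freely in codimension one;
\item[(iii)] $K_V$ and the pull-backs of $S_1,\dots,S_k$ are Cartier.
\end{description}
\end{definition}
Our main result is the following.
\begin{theorem}\label{T:ACC}
For every $N$, the canonical thresholds of all pairs $(X,S)$ of type $N$ satisfy ACC.
\end{theorem}
Stepanov's theorem is the case $V=\C^3$, $G=1$. Every pair on a terminal threefold is of type $4$, and every pair on an $n$-dimensional quotient singularity is of type $n$. In general $V$ need not be a complete intersection or belong to a bounded family.

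Since $V$ is Cohen--Macaulay, its embedding dimension is at most $\mult_0V+n-1$. Condition (iii) is automatic for the universal quasi-\'etale cover of $X$. Thus Conjecture~\ref{C:can} holds, with arbitrary $S$, for the germs whose universal cover has bounded multiplicity.

We deduce Theorem~\ref{T:ACC} from a stronger statement.
\begin{theorem}\label{T:mld}
Let $(P_i\in X_i,\ B_i=\sum_{l=1}^k b_{il}S_{il})$, $i=1,2,\dots$, be klt germs of type $N$, with $b_{il}>0$ and $a_i=\mld_{P_i}(X_i,B_i)\le1$. If the sequences $a_i,b_{i1},\dots,b_{ik}$ are non-decreasing, then they are eventually constant.
\end{theorem}
As $\sum_l b_{il}\le\dim X_i$, it follows that the minimal log discrepancies in $(0,1]$ of klt germs of type $N$ satisfy ACC when the coefficients lie in a set with the descending chain condition. In particular, they have a gap below $1$.
\begin{remark}
We do not prove Conjecture~\ref{C:can} in full. Already in dimension $4$ there are simply connected Gorenstein terminal singularities of arbitrarily large embedding dimension \cite{Kol}. The bound $N$ makes our limits noetherian, and we have not been able to remove it.
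\end{remark}

In Section~\ref{S:arcs} we express log discrepancies through twisted arcs, as in \cite{DL}, and choose an extremal arc on each germ. Section~\ref{S:lemmas} contains three general lemmas. In Section~\ref{S:bounded} we prove Theorem~\ref{T:mld} when these arcs have bounded Mather discrepancy. There we use limits in the spirit of \cite{dFM}, \cite{dFEM} and an approximation argument familiar from toric singularities \cite{Bor}. In Section~\ref{S:Mather} we show that the Mather discrepancy is indeed bounded, a statement of the kind conjectured for a fixed germ in \cite{MN}.

\section{Reduction to twisted arcs}\label{S:arcs}

\subsection{Reduction to minimal log discrepancies}
Let us deduce Theorem~\ref{T:ACC} from Theorem~\ref{T:mld}. Take a strictly increasing sequence of positive thresholds, and discard the finitely many terms which are reciprocals of integers. For each remaining term $c$, the pair $(X,cS)$ is canonical with coefficients less than $1$, hence klt. Some exceptional divisor with centre $C\subset S$ has log discrepancy $1$.

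Cut $X$ by $\dim C$ general hyperplanes and take a point of the section lying on $C$. By Bertini's theorem on a log resolution, the new pair is klt and has minimal log discrepancy $1$ at this point. The preimage of the section in $V$ is normal and is cut out by a regular sequence. So the new germ is of type $N$, with $G$ replaced by a stabilizer. This contradicts Theorem~\ref{T:mld}.

\subsection{Log discrepancy and twisted arcs}
Let $(X,B=\sum b_lS_l)$ be an $n$-dimensional klt germ of type $N$. Then $V$ is Gorenstein and canonical. Let $(R,\m)$ be its completed local ring. Choose a semi-invariant generator $\Omega$ of $\omega_V$ and semi-invariant equations $f_l$ of the pull-backs of the $S_l$. Define $\{u_1,\dots,u_n\}\in R$ by
$$du_1\wedge\dots\wedge du_n=\{u_1,\dots,u_n\}\,\Omega\,.$$

Let $g\in G$ have order $r$. An \emph{eigenfunction of weight} $\theta$ is a function $u$ with $g^*u=\exp(2\pi\sqrt{-1}\,\theta)u$. Write $R=\C[[x_1,\dots,x_N]]/I$, where the $x_j$ are algebraic eigenfunctions of weights $\theta_j\in(0,1]$. Let $L$ be the algebraic closure of $\C(s_1,\dots,s_n)$, and put $\partial_j=\partial/\partial s_j$.

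Consider a local $\C$-homomorphism $\gamma\colon R\to L[[t^{1/r}]]$ with $\gamma(x_j)\in t^{\theta_j}L[[t]]$. For a $p$-form $\eta$, let $\ord_\gamma\eta$ be the least $t$-order of the series $\gamma^*\eta(\partial_{j_1},\dots,\partial_{j_p})$. This does not depend on the coefficient field, because the $\partial_j$ form a basis of the $\C[[t]]$-derivations of $L[[t]]$. Put
$$\rho_p(\gamma)=\min_{u_j\in R}\ord_\gamma(du_1\wedge\dots\wedge du_p)\,.$$
We call $\gamma$ a \emph{$g$-arc}, or simply an \emph{arc}, if its \emph{Mather discrepancy} $\rho_n(\gamma)$ is finite. Arcs are injective. For an $\R$-Cartier divisor $D$ on $X$, put
$$A_D(\gamma)=\ord_\gamma\Omega-\ord_\gamma D\,.$$

\begin{lemma}\label{L:arcs}
The minimum of $A_B$ over all arcs, for all $g\in G$, is $\mld_P(X,B)$. On the arcs attaining it, each $\ord_\gamma f_l$ takes finitely many values. If $(X,D)$ is log canonical and $n_0(K_X+D)$ is Cartier, then $n_0A_D(\gamma)\in\Z_{\ge0}$.
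\end{lemma}
\begin{proof}
An arc induces a dominant map $\Spec L[[t]]\to X$. Lift it to a log resolution on which the fibre over $P$ is a divisor. The lift meets the boundary components $E_j$ with some integer multiplicities $n_j\ge0$, and $n_j>0$ for some $E_j$ over $P$. Logarithmic forms have non-negative order, so
$$A_D(\gamma)\ge\sum n_j\,a(E_j,X,D)\,,$$
where $a$ denotes the log discrepancy. This gives the lower bounds and, since $(X,B)$ is klt, the finiteness. The number $n_0A_D(\gamma)$ is the order of a rational pluricanonical form on $X$, hence an integer.

Finally, let $E$ compute the minimal log discrepancy. Complete along a divisor over $V$ lying above $E$, and let $g$ be a suitable generator of its inertia group. We get a $g$-arc with $A_B(\gamma)=a(E,X,B)$.
\end{proof}

\subsection{Extremal arcs}\label{SS:extremal}
From now on we assume that Theorem~\ref{T:mld} fails for some sequence. We may suppose that $n=\dim X_i$ is constant. Put $\bar a=\lim a_i$, $\bar b_l=\lim b_{il}$ and $\bar B_i=\sum\bar b_lS_{il}$. For each $i$ choose an arc $\gamma_i$ for which
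\begin{equation}\label{E:lex}
(A_{B_i},\,A_{\bar B_i},\,\rho_1,\dots,\rho_n)
\end{equation}
is lexicographically minimal. It exists by Lemma~\ref{L:arcs}. We usually omit the index $i$ and write
$$\alpha=\ord_\gamma\Omega\,,\quad \mu_l=\ord_\gamma f_l\,,\quad\rho_p=\rho_p(\gamma)\,,\quad\rho=\rho_n\,.$$
Note that $\sum b_l\mu_l<\alpha\le\rho$. Since the sequences do not all stabilize, for every $i$ we have
\begin{equation}\label{E:strict}
A_{\bar B}(\gamma)<\bar a\le1\,.
\end{equation}

\begin{lemma}\label{L:gap}
There is a positive integer $p_0$ such that, with $\eps=1/p_0$, for all large $i$ there is a klt boundary $B'\ge B$ with $A_{B'}(\gamma)\le1-3\eps$.
\end{lemma}
\begin{proof}
By ACC for log canonical thresholds \cite{HMX}, the pair $(X,\bar B)$ is log canonical for large $i$. We apply the theorem on decomposable complements \cite[Theorem~1.10]{HLS}, which builds on \cite{Bir}. It gives $B^+=\sum\kappa_jB_j^+\ge\bar B$ with $\sum\kappa_j=1$, where each $(X,B_j^+)$ is log canonical and $n_0(K_X+B_j^+)\sim0$. The integer $n_0$ and the finite set of possible $\kappa_j>0$ are independent of $i$.

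By Lemma~\ref{L:arcs} and \eqref{E:strict}, $A_{B^+}(\gamma)$ lies in a fixed finite subset of $[0,1)$. Take $B'=(B+B^+)/2$.
\end{proof}

Fix a non-principal ultrafilter on the set of indices $i$. Limits and the words ``almost all'' refer to it, and ${}^*M$ denotes the ultraproduct of the sets $M_i$. An element of ${}^*\R$ is \emph{finite} if it is represented by a bounded sequence. An element of ${}^*(L((t)))$ whose order is bounded below has a coefficientwise \emph{reduction} in $({}^*L)((t))$. Reduction is surjective, and it kills exactly the elements of infinite order.

We shall reach a contradiction in Section~\ref{S:bounded} if $\rho$ is finite, and in Section~\ref{S:Mather} if it is infinite.

\section{Three lemmas}\label{S:lemmas}

\subsection{Lifting approximate arcs}
We recall a fact from duality. Let $T$ be a Gorenstein local ring and $T/I'$ a reduced quotient of pure codimension $d$. Suppose that $\Phi_1,\dots,\Phi_d\in I'$ generate $I'$ at its minimal primes. Mapping the Koszul complex to a free resolution of $T/I'$ gives a $T$-linear map
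\begin{equation}\label{E:link}
\omega_{T/I'}=\operatorname{Ext}^d_T(T/I',\omega_T)\to\omega_T/(\Phi)\omega_T\,,
\end{equation}
which is generically inverse to the Poincar\'e residue.

For eigenfunctions $\Phi_1,\dots,\Phi_{N-n}\in I$, let $\Delta$ be their Jacobian with respect to $x_{n+1},\dots,x_N$. Put $J=\{x_1,\dots,x_n\}$.
\begin{lemma}\label{L:Hensel}
\begin{description}
\item[(i)] If $\Delta\ne0$ in $R$, there is an eigenfunction $\lambda$ such that $\lambda I\subset(\Phi)$ and $\Delta=\lambda J$ in $R$.
\item[(ii)] Let $x_j'\in t^{q\theta_j}L((t))$, $q\in\Z$, have positive orders. Suppose that $\Delta(x')$ and $\lambda(x')$ have order at most $C$, and that $\ord\Phi(x')\ge C'>2C$. Then there is a solution $x_j''\in t^{q\theta_j}L((t))$ of $I$ with $x_j''=x_j'$ for $j\le n$ and $\ord(x''-x')\ge C'-C$.
\item[(iii)] If $\ord_\gamma(dx_1\wedge\dots\wedge dx_n)=\rho$, we can choose $\Phi$ so that $\ord_\gamma\Delta\le(N+1)\rho$.
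\end{description}
\end{lemma}
\begin{proof}
For (i), take the image of $\Omega$ under \eqref{E:link}. For (ii), solve $\Phi=0$ by Newton's method. The solution has $\lambda\ne0$, so it satisfies $I$.

For (iii), let $y_1,\dots,y_n$ be general linear forms. Then $R$ is finite, flat and Gorenstein over $\C[[y]]$, so its Noether and Dedekind differents agree \cite{Stacks}. Hence $\{y_1,\dots,y_n\}$, which has order at most $\rho$, annihilates $\Omega^1_{R/\C[[y]]}$. Its $N$th power lies in the zeroth Fitting ideal of this module, and thus in the Jacobian ideal of $R$. So some maximal Jacobian minor of some system $\Phi$ of eigenfunctions has order at most $N\rho$. The element $\lambda$ given by \eqref{E:link} divides all these minors of $\Phi$. Finally, $\ord_\gamma J\le\rho$.
\end{proof}

\subsection{Splitting a root}
The next lemma is a form of the summation theorem for multiplier ideals of Musta\c t\u a and Takagi, proved as in \cite{JM}.

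Let $Z$ be the spectrum of a reduced equidimensional quotient of a power series ring over a field of characteristic $0$. Let $\varpi$ be a rational top form on $Z$, and $D$ a real combination of principal divisors. Assume that
$$A'(E)=1+\ord_E\varpi-\ord_ED>0$$
for every divisor $E$ over $Z$. For an arc on $Z$, put $A'(\gamma)=\ord_\gamma\varpi-\ord_\gamma D$. Here $\varpi$ is evaluated on derivations taken among $t\partial_t,\partial_1,\dots,\partial_n$, and the value is assumed non-zero.
\begin{lemma}\label{L:split}
If $u^p=v+w$ in the ring of rational functions on $Z$, then $u=u_1+u_2$, where along every divisor over $Z$ and every arc
\begin{align*}
p(\ord u_1+A')&>\min\{\ord v,\ (1-\eps)\ord v+\eps\ord w\}\,,\\
p(\ord u_2+A')&>\min\{\ord w,\ (1-\eps)\ord v+\eps\ord w\}\,.
\end{align*}
An infinite right-hand side means that $u_j$ vanishes on that component.
\end{lemma}
\begin{proof}
We may assume that $Z$ is irreducible and $vw\ne0$. Take a log resolution $Y$ of all the data on which $v/w$ is a morphism to $\mathbb P^1$ \cite{Tem}. Put
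$$D_\tau=\tfrac{1-\tau}p\operatorname{div}v+\tfrac\tau p\operatorname{div}w\,,\qquad \mathcal L(\Gamma)=\cO_Y(\lceil\operatorname{div}\varpi-D-\Gamma\rceil)\,,$$
and write $\wedge$ for the minimum of two divisors. Locally $D_0\le D_\eps\le D_1$ or $D_1\le D_\eps\le D_0$. Hence the sequence
$$0\to\mathcal L(D_\eps)\to\mathcal L(D_0\wedge D_\eps)\oplus\mathcal L(D_\eps\wedge D_1)\to\mathcal L(D_0\wedge D_1)\to0$$
is exact. Since $A'>0$, the function $u$ is a section of the last sheaf. Relative Kawamata--Viehweg vanishing \cite{Mur} gives $H^1(Y,\mathcal L(D_\eps))=0$, so $u$ lifts to the middle term. This proves the inequalities for the divisors on $Y$. The others follow as in Lemma~\ref{L:arcs}.
\end{proof}

\subsection{Constructing a valuation}
Let $\mathbf k$ be a field of characteristic $0$, and $\cA$ a $\mathbf k$-algebra graded by a lattice, with an invertible homogeneous element $t$. Let $\Lambda$ be a graded $\mathbf k[t]$-subalgebra with $\Lambda[t^{-1}]=\cA$. Put $\nu(u)=\sup\{j\,|\,u\in t^j\Lambda\}$.
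\begin{lemma}\label{L:DVR}
Suppose that for all homogeneous $u$ and all $p\ge1$
\begin{equation}\label{E:BS}
\nu(u^p)\le p(\nu(u)+1-\eps)\,.
\end{equation}
Let $\Theta\colon\Lambda^{m+1}\to\Lambda$ be alternating and a $\mathbf k$-derivation in each argument; it extends to $\cA$. Let $\Delta_0\in\cA$ be a multiple of $J_0=\Theta(t,u_1,\dots,u_m)$ with $\nu(\Delta_0)<\infty$.

Then there are an integer $e\ge1$ and a $\mathbf k[t]$-homomorphism $\iota\colon\cA\to\kappa((t^{1/e}))$ with $\ord\iota(\Lambda)\ge0$ and $\iota(\Delta_0)\ne0$. Here $\kappa$ is the algebraic closure of the residue field of $\operatorname{Frac}\iota(\cA)$. If $\kappa$ has transcendence degree at most $m$ over $\mathbf k$, then $\kappa\simeq\overline{\mathbf k(s_1,\dots,s_m)}$ and
\begin{equation}\label{E:gain}
\ord\det(\partial_j\iota(u_l))\le\ord\iota(J_0)-1+1/e\,.
\end{equation}
\end{lemma}
\begin{proof}
The function $\bar\nu(u)=\lim\nu(u^p)/p$ satisfies $\bar\nu(uv)\ge\bar\nu(u)+\bar\nu(v)$ and $\bar\nu(u+v)\ge\min\{\bar\nu(u),\bar\nu(v)\}$. It is invariant under the torus of the grading, so its value on any element is the minimum over the homogeneous components. Hence $\nu\le\bar\nu\le\nu+1-\eps$ on all of $\cA$.

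Thus no multiple of a finite value of $\bar\nu$ has fractional part above $1-\eps$. It follows that all finite values lie in $\frac1{e_0}\Z$ for some $e_0$. Also $\Lambda=\{\bar\nu\ge0\}$ and $\sqrt{t\Lambda}=\{\bar\nu>0\}$.

Choose a minimal prime $\mathfrak p$ of $t\Lambda$ not containing $\Delta_0^{e_0}t^{-e_0\bar\nu(\Delta_0)}$, and put
$$W(u)=\sup_{h\in\Lambda\setminus\mathfrak p}\bar\nu(hu)\,.$$
This function satisfies the same two inequalities, and $W(u^p)=pW(u)$. Since $\mathfrak p$ is minimal, $W(u)=0$ exactly when $hu\in\Lambda\setminus\mathfrak p$ for some $h\in\Lambda\setminus\mathfrak p$. In that case $W(uv)=W(v)$ for all $v$. Apply this to $u^{e_0}t^{-e_0W(u)}$ for any $u$ with $W(u)<\infty$. We see that $W$ is a discrete valuation of $\cA/\{W=\infty\}$, that $W(\Delta_0)<\infty$, and that the valuation ring $\cO$ is the image of $\Lambda_{\mathfrak p}$.

The map $\Theta$ extends to $\Lambda_{\mathfrak p}$ and is $t$-adically continuous, so it descends to $\cO$. Embed $\cO$ in its completed strict henselization $\kappa[[\pi]]$, where $\pi^e=t$. This defines $\iota$.

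Continuous differentials of $\kappa[[\pi]]$ are spanned by $d\pi$ and the differentials of a transcendence basis of $\kappa$. Since $\iota(J_0)\ne0$, this basis has at least $m$ elements. If it has exactly $m$, then $\Theta=\chi\,\partial_\pi\wedge\partial_1\wedge\dots\wedge\partial_m$ with $\ord\chi\ge0$. Now \eqref{E:gain} follows from $\ord\partial_\pi t=1-1/e$.
\end{proof}

\section{Ascending chain condition for bounded Mather discrepancy}\label{S:bounded}
Suppose that $\rho$ is finite. Then so are $\alpha$ and the $\mu_l$.

\subsection{The limit germ}
Put $\mathbf k={}^*\C$ and
$$R_\infty={}^*R\Big/\bigcap_{j\in\mathbb N}{}^*\m^j=\mathbf k[[x_1,\dots,x_N]]/I_\infty\,.$$
We speak of \emph{limits} and \emph{lifts} with respect to the map ${}^*R\to R_\infty$. Limits of eigenfunctions in $I$ generate a dense subideal of $I_\infty$, so they generate $I_\infty$.

Let $y_1,\dots,y_n$ be general linear forms. They generate a reduction of $\m$, so Skoda's theorem \cite[\S9.6]{Laz} gives, for the multiplier ideals on $V$,
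\begin{equation}\label{E:Skoda}
\overline{\m^j}\subset\mathcal J(V,\m^j)\subset(y)\,\m^{j-n}\qquad(j\ge n)\,.
\end{equation}
Consequently $R_\infty$ is reduced and finite over $\mathbf k[[y]]$, and $R$ is free of bounded rank over $\C[[y]]$.

\begin{lemma}\label{L:minor}
After renumbering the coordinates, we can choose $\Phi$ so that the orders along $\gamma$ of all lifts of the limit of $\Delta$ have a finite upper bound.
\end{lemma}
\begin{proof}
Let $\mathfrak q\subset R_\infty$ be the ideal of elements having, for every $j\in\mathbb N$, a lift of order at least $j$. Let $u$ lift a non-zero element of $\mathbf k[[y]]$. Its norm $\operatorname{Nm}u\in\C[[y]]$ has non-zero limit, so it has finite multiplicity. On a smooth germ the log canonical threshold is at least the inverse of the multiplicity. Therefore
$$\ord_\gamma u\le\ord_\gamma\operatorname{Nm}u\le\mult(\operatorname{Nm}u)\cdot\ord_\gamma(dy_1\wedge\dots\wedge dy_n)\,,$$
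and the last factor equals $\rho$. The bound does not depend on the lift.

So $\mathfrak q\cap\mathbf k[[y]]=0$, and $\mathfrak q$ lies in an $n$-dimensional minimal prime of the reduced ring $R_\infty$. By the Jacobian criterion, some minor of eigenfunctions has its limit outside this prime.
\end{proof}

\subsection{The limit arc}
Let $\Sigma\subset{}^*\Q$ be the group generated by $1$, $\alpha$, the $\theta_j$ and the $\mu_l$. It is a lattice, and $\Sigma\cap{}^*\Z=\Z$ because its elements are finite. For almost all $i$, taking the $i$th terms of the generators defines a homomorphism $\Sigma\to\Q$, $\theta\mapsto\theta(i)$. Fix one such index $i_0$.

For $\theta\in\Sigma$, let $R_\theta\subset R_\infty$ consist of the limits of eigenfunctions of weight $\theta$. Put $\cA=\bigoplus_{\theta\in\Sigma}t^{-\theta}R_\theta$. Let $\Lambda$ be spanned by the elements $t^{-\theta}u$ such that $u$ has a lift of weight $\theta$ and of order at least $\theta$. Thus $\Lambda$ contains $R_0$ and the elements $t^{-\theta_j}x_j$ and $t^{-\mu_l}f_l$.

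Let us check \eqref{E:BS}. Take a homogeneous element with finite $\nu$, and a lift $u$ of the right weight and of maximal order. If \eqref{E:BS} fails, then $u^p=v+w$, where $w$ has zero limit and $\ord_\gamma v\ge p(\ord_\gamma u+1-\eps)$. Apply Lemma~\ref{L:split} to $\Spec R$, $\Omega$ and $B'$. We get $u=u_1+u_2$ in $R$, where $u_2$ has zero limit by \eqref{E:Skoda}, and
$$\ord_\gamma u_1>\ord_\gamma u+(1-\eps)^2-(1-3\eps)>\ord_\gamma u\,.$$
The component of $u_1$ of the same weight as $u$ contradicts the choice of $u$.

Define $\Theta=t^\alpha\,\partial_t\wedge\Omega^{-1}$ on $\cA$, where $\Omega^{-1}$ is the bracket $\{\cdots\}$ and $\partial_tt^\theta=\theta t^{\theta-1}$. Evaluated on lifts along $\gamma$, it is the Jacobian with respect to $t,s_1,\dots,s_n$ multiplied by a unit of $L[[t]]$. So it preserves $\Lambda$. We have
$$\Theta(t,t^{-\theta_1}x_1,\dots,t^{-\theta_n}x_n)=t^{\alpha-\theta_1-\dots-\theta_n}J\,.$$

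Take for $\Delta_0$ the limit of $\Delta=\lambda J$ from Lemma~\ref{L:minor}, multiplied by a suitable power of $t$. Lemma~\ref{L:DVR} with $m=n$ gives $\iota$ and $e$. Put $\beta_j=\iota(t^{-\theta_j}x_j)$. For $u=\sum u_px^p\in R_\theta$, with $p$ a multi-index, we have
\begin{equation}\label{E:series}
\iota(t^{-\theta}u)=\sum u_p\,t^{\sum p_j\theta_j-\theta}\beta^p\,.
\end{equation}
Indeed, the exponent is an integer, equal to $\sum p_j\theta_j(i_0)-\theta(i_0)$, so it tends to infinity with $|p|$. Moreover, each tail of $u$ is an $R_0$-combination of finitely many of its monomials.

By \eqref{E:series}, the substitution $x_j\mapsto t^{\theta_j(i_0)}\beta_j$ defines a local homomorphism on $R_\infty[[t^{1/r_0}]]$, for a suitable integer $r_0$. Its image is a noetherian local domain of dimension at most $n+1$, and its fraction field contains $\iota(\cA)$. By Abhyankar's inequality, $\kappa$ has transcendence degree at most $n$. Thus \eqref{E:gain} holds, and we may regard $\kappa$ as a subfield of ${}^*L$.

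\subsection{Changing the twist}
For almost all $i$, the character $\theta\mapsto\theta(i)$ generates a finite subgroup of $\operatorname{Hom}(\Sigma/\Z,\R/\Z)$. No non-zero element of $\Sigma/\Z$ annihilates almost all of these subgroups. By duality, they become dense in the limit. Hence there are integers $q_i$ and homomorphisms $\psi_i\colon\Sigma\to\Q$ such that
$$\psi_i(1)=e\,,\qquad\psi_i(\theta)\equiv q_i\theta(i)\pmod\Z\,,\qquad\lim\psi_i(\theta)=e\,\theta(i_0)\,.$$

Choose representatives of the series $\beta_j(t^e)$ in ${}^*(L[[t]])$, and put
$$x_j'=t^{\psi(\theta_j)}\beta_j(t^e)\,.$$
Their orders are bounded below by a positive constant. For an eigenfunction $u$ of weight $\theta\in\Sigma$, formula \eqref{E:series} shows that $t^{-\psi(\theta)}u(x')$ reduces to $\iota(t^{-\theta}u)(t^e)$. So $\Phi(x')$ has infinite order, while $\Delta(x')$, $\lambda(x')$ and $J(x')$ have finite order.

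Lemma~\ref{L:Hensel} now gives a $g^{q_i}$-arc $\gamma_i'$ on $V_i$ for almost all $i$. By \eqref{E:gain}, and because $t^{-\mu_l}f_l\in\Lambda$,
$$\ord_{\gamma'}\Omega\le\psi(\alpha)-e+1\,,\qquad\ord_{\gamma'}f_l\ge\psi(\mu_l)\,.$$
Write $A_0=A_{\bar B_{i_0}}(\gamma_{i_0})$. Lemma~\ref{L:arcs} and \eqref{E:strict} give
$$\bar a\le\lim A_{B_i}(\gamma_i')\le eA_0-e+1\le A_0<\bar a\,.$$
This is a contradiction.

\section{The Mather discrepancy of an extremal arc}\label{S:Mather}
Suppose now that $\rho$ is infinite. We shall construct an arc for which \eqref{E:lex} is smaller. In this section $\ord$ means the order along $\gamma$ unless another arc is indicated.

\subsection{Fixing the slow coordinates}
By Gaussian elimination we can number the coordinates so that $\ord(dx_1\wedge\dots\wedge dx_p)=\rho_p$ for all $p\le n$. The differences $w_p=\rho_p-\rho_{p-1}$, where $\rho_0=0$, are positive and non-decreasing. Let $d<n$ be the number of $p$ with $\lim w_p/\rho=0$. Put $m=n-d$, and fix a real $\delta>0$ with $w_{d+1}\ge2\delta\rho$. Choose $\Phi$ as in Lemma~\ref{L:Hensel}~(iii).

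Take the algebraic closure of $\C(t,t^{-\theta_1}x_1,\dots,t^{-\theta_d}x_d)$ in $L((t))$ and complete it. The residue field $K$ is algebraically closed. It has transcendence degree $d$, because $dx_1\wedge\dots\wedge dx_d\ne0$. After a change of the coefficient field, the completed field is $K((t))$ and $L=\overline{K(s_1,\dots,s_m)}$. Write $\Jac$ for the Jacobian with respect to $s_1,\dots,s_m$.

The derivatives of all the $x_j$ with respect to $s_1,\dots,s_m$ have order at least $w_{d+1}$. Hence along $\gamma$
$$x_j=c_j+t^{\theta_j}y_j\,,\qquad c_j\in t^{\theta_j}K[[t]]\,,\qquad\ord y_j\ge\delta\rho\,,$$
with $y_j=0$ for $j\le d$. We may assume that $x_{d+1}-c_{d+1}$ has order $w_{d+1}$, with leading coefficient outside $K$.

Every arc with $x_j=c_j$ for $j\le d$ satisfies
\begin{equation}\label{E:Omega}
\ord\Omega=\rho_d+\ord\Jac(x_{d+1},\dots,x_n)-\ord J\,.
\end{equation}
We regard an eigenfunction of weight $\theta\in(0,1]$, divided by $t^\theta$, as a power series in $y=(y_{d+1},\dots,y_N)$ with coefficients in $t^{-1}K[[t]]$.

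\subsection{A finitely generated field}
Consider the elements of ${}^*(L((t)))$ of order at least $-C\rho$ for some real $C$, modulo those of order at least $C\rho$ for every real $C$. They form a henselian valued field $H$, on which $\partial_t$ and the $\partial_j$ act. By countable saturation, $H$ is complete for the real valuation $\lim(\ord/\rho)$. Let $F\subset H$ be the field obtained in the same way from $K((t))$. It has the same value group.

Let $\widehat{\mathcal E}$ be the closure of $F(y)$ in $H$. Truncate the series $\Phi$ at a large finite degree. Newton's method, started at $y$, converges to a simple solution $y'$ of the truncated system, with $y'_j=y_j$ for $j\le n$. Applied to the full system and started at $y'$, it converges to $y$. Hence $\mathcal E=F(y')$ is dense in $\widehat{\mathcal E}$. It is a finite extension of the purely transcendental field $F(y_{d+1},\dots,y_n)$.

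\begin{lemma}\label{L:Abh}
There are $u_1,\dots,u_m\in\mathcal E$ of order $0$ with $\ord\Jac(u)=0$.
\end{lemma}
\begin{proof}
We use a N\'eron-type smoothing, cf.\ \cite{Pop}. Let $F_j$ be the algebraic closure of $F(y_{d+1},\dots,y_{d+j})$ in $H$, and write $\eta=y_{d+j}$.

Given finitely many non-zero polynomials over $F_{j-1}$, let $a$ be the average of those of their roots which are closest to $\eta$. These roots are permuted by the Galois group of $H$, so $a\in F_{j-1}$. Choose $b\in F$ with $\ord b=\ord(\eta-a)$, and put $v=(\eta-a)/b$. Every root $\xi$ satisfies
$$\ord(\eta-\xi)=\min\{\ord(a-\xi),\ord b\}\,.$$
So the value at $\eta$ of each given polynomial is a constant times an element of $\cO_{F_{j-1}}[v]$ of order $0$.

The ring $\cO_{F_j}$ is ind-\'etale over the valuation ring of $F_{j-1}(\eta)$, since the value groups agree and the residue characteristic is $0$. By descending induction on $j$, every finite subset of $\cO_{F_m}$ lies in a subring $\mathcal B$ which is \'etale over a polynomial ring $\cO_F[v_1,\dots,v_m]$. Here $y_{d+j}=a_j'+b_j'v_j$ with $a_j'\in F_{j-1}\cap\operatorname{Frac}\mathcal B$ and $b_j'\in F$.

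By Hensel's lemma there is an $\cO_F$-embedding $\sigma\colon\mathcal B\to\cO_H$ with $\sigma(v_j)=s_j$. Choose $\mathcal B$ to contain the elements $t^{-\lfloor\delta\rho\rfloor}y_j'$. Let it also contain, as units, the values at $y'$ of the truncations of $\Delta,\lambda,J,f_l$, divided by suitable powers of $t$.

If the truncation degree is large enough, Lemma~\ref{L:Hensel} turns $\sigma(y')$ into a $g$-arc along which $J$ and the $f_l$ have the same orders as along $\gamma$. The change of variables is triangular, so
$$\Jac(\sigma y_{d+1},\dots,\sigma y_n)=\prod b_j'\,,\qquad\Jac(y_{d+1},\dots,y_n)=\Jac(v)\prod b_j'\,.$$
By \eqref{E:Omega} and the minimality of $A_B(\gamma)$, we get $\ord\Jac(v)=0$. The residues of the $v_j$ are algebraic over the residue field of $\mathcal E$. So that field also contains $m$ elements with non-zero Jacobian.
\end{proof}

Put $\bar H=({}^*L)((t))$ and $\bar F=({}^*K)((t))$. Then $\bar F$ is algebraically closed in $\bar H$. Let $\bar{\mathcal E}\subset\bar H$ be the field of reductions of elements of $\mathcal E$, or equivalently of $\widehat{\mathcal E}$. These three fields are the residue fields of $H$, $F$, $\mathcal E$ for the coarser valuation ``order modulo $\Z$''. By Lemma~\ref{L:Abh}, $\bar{\mathcal E}$ is finite over $\bar F(\bar u_1,\dots,\bar u_m)$.

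The relative form $t^{\rho_d-\alpha}\Omega/(dx_1\wedge\dots\wedge dx_d)$ equals $du_1\wedge\dots\wedge du_m$ times an element of $\widehat{\mathcal E}$ of order $0$. So it reduces to a non-zero $m$-form $\omega$ of $\bar{\mathcal E}/\bar F$. Let $\phi_l$ be the reduction of $t^{-\mu_l}f_l$, and $h$ that of $t^{-w_{d+1}}(x_{d+1}-c_{d+1})$. All of them have order $0$, and $h\notin\bar F$.

\begin{lemma}\label{L:transfer}
Let $\iota\colon\bar{\mathcal E}\to\bar H(t^{1/e})$ be an $\bar F$-embedding with $\iota^*\omega\ne0$. For almost all $i$ there is $\gamma_\iota$, with $x_j=c_j$ for $j\le d$, which becomes a $g^e$-arc when $t$ is replaced by $t^e$, and
$$\ord_{\gamma_\iota}\Omega=\alpha+\ord\iota^*\omega\,.$$
Moreover, let $u$ be a power series in $y$ over $K((t))$ with coefficients of order at least $-C\rho$. If $u$ has reduction $\bar u$ along $\gamma$, then it has reduction $\iota(\bar u)$ along $\gamma_\iota$.
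\end{lemma}
\begin{proof}
Send each $u_j$ to a lift of $\iota(\bar u_j)$. This embeds $F(u_1,\dots,u_m)$ in $H(t^{1/e})$ and preserves the coarser valuation. For that valuation $\mathcal E$ is unramified over $F(u_1,\dots,u_m)$. By Hensel's lemma the embedding extends to an embedding $\sigma$ of $\mathcal E$ inducing $\iota$, and by continuity it extends to $\widehat{\mathcal E}$.

The point $\sigma(y)$ satisfies $\Phi=0$ in $H(t^{1/e})$, and $\sigma$ changes orders by finite amounts. Apply Lemma~\ref{L:Hensel} and \eqref{E:Omega}.
\end{proof}

Let $z$ be a divisorial valuation of $\bar{\mathcal E}/\bar F$. Write $z(\omega)$ for the order of $\omega$ plus $1$, and put
$$A(z)=z(\omega)-\sum\bar b_lz(\phi_l)\,.$$
Write the completion at $z$ as $\kappa(z)((\zeta))$, with $\zeta\in\bar{\mathcal E}$ and with a coefficient field algebraic over a subfield of $\bar{\mathcal E}$ containing $\bar F$.

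Take any $\bar F$-embedding $\iota\colon\kappa(z)(\zeta)\to\bar H(t^{1/e})$ which does not kill $m$-forms. Such embeddings exist by Puiseux's theorem. Algebraic power series converge, so for large $M\in\mathbb N$ the substitution $\zeta\mapsto t^M\iota(\zeta)$ defines an embedding $\iota_M$ of $\bar{\mathcal E}$. For each non-zero function or $m$-form $u$, with initial term $\operatorname{in}u$, we have
\begin{equation}\label{E:M}
\ord\iota_M(u)=Mz(u)+\ord\iota(\operatorname{in}u)\qquad(M\gg0)\,.
\end{equation}
Put $\gamma_M=\gamma_{\iota_M}$. By Lemma~\ref{L:transfer},
\begin{equation}\label{E:slope}
\lim_iA_B(\gamma_M)=MA(z)+\text{const}\qquad(M\gg0)\,.
\end{equation}
In particular, $A(z)\ge0$ for every $z$.

\subsection{Log canonical places at infinity}
Let $Z$ be the closure of the part $t\ne0$ of
$$\{x_1=c_1,\dots,x_d=c_d\}\subset\Spec K[[t^{1/r},x]]/I\,.$$
Put
$$\varpi=t^{\rho_d}\frac{\Omega}{dx_1\wedge\dots\wedge dx_d}\wedge\frac{dt}t\,,\qquad D=B'-\eps\operatorname{div}t\,.$$

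The arc $\gamma$ induces a divisorial valuation of $\C(x_1,\dots,x_d,t^{1/r})$, and $K[[t^{1/r}]]$ is a regular extension of its valuation ring. So $Z$ comes by regular base change from a birational model over $V\times\mathbb A^1$, and $\varpi$ corresponds to $\Omega\wedge dt/t$. Since $(V,B')$ is klt, Lemma~\ref{L:split} applies to $Z$. On $\gamma$ and on the $\gamma_\iota$ we have $A'=A_{B'}+\eps$. In particular $A'(\gamma)\le1-2\eps$.

The cyclic group generated by $g$ acts on $Z$, fixing the $y_j$. Call $u$ \emph{admissible of level} $\ell\in\R$ if it is an invariant element of $t^{-\lceil\ell\rho\rceil}\cO_Z$ whose order along $\gamma$ is bounded below. Let $\cA\subset\bar{\mathcal E}$ be the ring of reductions of admissible elements. For $u\in\cA$, let $\deg u$ be the infimum of the levels of its admissible representatives. We record four properties.
\begin{description}
\item[(a)] $\cA$ contains $\bar F$, $h$ and the $\phi_l$, and $\deg\phi_l\le\lim\mu_l/\rho$. Its fraction field is $\bar{\mathcal E}$, because $F(y)$ is dense in $\widehat{\mathcal E}$.
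\item[(b)] Each space $\{\deg\le\ell\}$ has finite dimension over $\bar F$. Indeed, since $\ord y_j\ge\delta\rho$, it consists of reductions of polynomials of bounded degree in $y$.
\item[(c)] The multiderivation $\Theta=\partial_t\wedge\omega^{-1}$ preserves $\cA$ and $\cA^\circ=\cA\cap({}^*L)[[t]]$. With $\alpha_0=\lim\alpha/\rho$, we have
$$\deg\Theta(t,v_1,\dots,v_m)\le\sum\deg v_j-\alpha_0\,.$$
Indeed, on representatives $\Theta$ is given by
$$\pm t^{\alpha-\rho_d}(\partial_t\wedge\Omega^{-1})(x_1-c_1,\dots,x_d-c_d,\,\cdots)\,,$$
and along $\gamma$ this is a unit times the Jacobian with respect to $t,s_1,\dots,s_m$.
\item[(d)] In Lemma~\ref{L:split}, let $u,v,w$ be admissible, with $v,w$ of levels $p\ell_1,p\ell_2$. Then $u_1,u_2$ can be taken admissible, and the reduction of $u_1$ has degree at most $\max\{\ell_1,(1-\eps)\ell_1+\eps\ell_2\}$.
\end{description}
To prove (d), first average $u_1$ and $u_2$ over the group. If $\ell$ is the maximum in (d), the inequalities along divisors show that $t^{\lceil\ell\rho\rceil+2}u_1\varpi$ is regular on a resolution. So it lies in $\omega_Z$. By \eqref{E:link}, $\omega_Z\subset t^{-\rho_d}\cO_Z\,\varpi$, and $\lim\rho_d/\rho=0$. The same argument applies to $u_2$.

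\begin{lemma}\label{L:deg}
For $u\in\cA$ we have $\deg u^p=p\deg u$.
\end{lemma}
\begin{proof}
Suppose that $\deg u^p<p\ell_1$ with $\ell_1<\deg u$, and let $\ell_2>\deg u$. Take a representative $\tilde u$ of $u$ of level $\ell_2$, and a representative $v$ of $u^p$ of level $p\ell_1$. Then $w=\tilde u^p-v$ has infinite order, and so does the element $u_2$ of Lemma~\ref{L:split}. By (d), $\deg u\le(1-\eps)\ell_1+\eps\ell_2$. This is false for $\ell_2$ close to $\deg u$.
\end{proof}

Fix a smooth projective model of $\bar{\mathcal E}/\bar F$ on which the divisors of $\omega,h,\phi_l$ are supported in a simple normal crossing divisor. Let $\mathcal D$ be the set of its components $z$ with $A(z)=0$.
\begin{lemma}\label{L:place}
Every monomial $u\notin\bar F$ in $h,\phi_1,\dots,\phi_k$ with non-negative exponents has a pole along some $z\in\mathcal D$.
\end{lemma}
\begin{proof}
Choose a transcendence basis $v_1,\dots,v_m\in\cA$, and put $J_0=\Theta(t,v_1,\dots,v_m)$. The elements $u^pJ_0$ are linearly independent. By (b), one of them, say $u_0$, has $\deg u_0>\deg J_0$.

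We follow Berkovich's construction of multiplicative seminorms \cite[\S1.2]{Ber}. Consider the functions $z\colon\cA\to\R\cup\{\infty\}$ such that $z\ge-\deg$, $z(1)=0$, and
\begin{gather}
z(a+b)\ge\min\{z(a),z(b)\}\,,\quad z(ab)\ge z(a)+z(b)\,,\quad z(a^p)=pz(a)\,,\notag\\
z(\Theta(t,a_1,\dots,a_m))\ge\sum z(a_j)+\alpha_0\,.\label{E:log}
\end{gather}
By (c) and Lemma~\ref{L:deg}, $-\deg$ is one of them.

If $z$ is such a function and $z(b)<\infty$, then so is
$$z_b(a)=\lim_p\,(z(b^pa)-pz(b))\,,$$
and $z_b\ge z$. To see \eqref{E:log} for $z_b$, note that $b^{p(m+1)}\Theta(t,a_1,\dots,a_m)$ is a signed sum of terms $a_0'\Theta(t,a_1',\dots,a_m')$, where the $a_j'$ are a permutation of $b^p,b^pa_1,\dots,b^pa_m$. We also have $z_b(ba)=z(b)+z_b(a)$ for all $a$. This identity persists under further such operations and under suprema of chains.

Start with $(-\deg)_{u_0}$ and apply Zorn's lemma. We get a function $z_0$ as above which is additive on products and has $z_0(u_0)=-\deg u_0$. Since $z_0(J_0)\ge-\deg J_0$, it follows that $z_0(u)<0$ and $z_0(J_0)<\infty$.

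By \eqref{E:log}, the prime ideal $\{z_0=\infty\}\cap\bar F[v_1,\dots,v_m]$ is stable under partial derivatives, so it is zero. Hence $z_0$ is a real valuation of $\bar{\mathcal E}/\bar F$. By multilinearity in logarithmic differentials, \eqref{E:log} holds on all of $\bar{\mathcal E}$.

Apply \eqref{E:log} to logarithmic coordinates at the centre of $z_0$ on our model. Let $z_j$ be the boundary components through the centre, and let $\tau_j>0$ be the values of $z_0$ on their equations. We obtain $\sum\tau_jz_j(\omega)\le-\alpha_0$, and therefore
$$\sum\tau_jA(z_j)\le-\alpha_0+\sum\bar b_l\lim\mu_l/\rho=0\,.$$
The last equality holds because $\alpha-\sum b_l\mu_l$ is finite. So all the $z_j$ lie in $\mathcal D$. Finally, $\sum\tau_jz_j(u)=z_0(u)<0$.
\end{proof}

\subsection{Moving the arc}
Fix $z\in\mathcal D$. In the graded ring $\gr_z\cA$, let $\Lambda$ be spanned by the initial terms of the elements of $\cA^\circ$. On a homogeneous element, $\nu$ is then the supremum of the orders of the elements of $\cA$ with that initial term.
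\begin{lemma}\label{L:gr}
The function $\nu$ is finite on non-zero elements and satisfies \eqref{E:BS}.
\end{lemma}
\begin{proof}
Suppose that $u,v\in\cA$ satisfy
$$z(u^p-v)>pz(u)\,,\qquad\ord v\ge p(\ord u+1-\eps)\,.$$
We claim that there is $u_1\in\cA$ with
\begin{equation}\label{E:improve}
\operatorname{in}u_1=\operatorname{in}u\,,\quad\ord u_1>\ord u\,,\quad\deg u_1\le\max\{\deg u,(\deg v)/p\}\,.
\end{equation}
Apply Lemma~\ref{L:split} to representatives of $u$ and $v$, and reduce. The bound on the degree is (d). Along $\gamma$ we get
$$\ord u_1>\ord u+(1-\eps)^2-(1-2\eps)>\ord u\,.$$
Since $B'\ge B$ and $A(z)=0$, formula \eqref{E:slope} shows that $A'(\gamma_M)$ is bounded above independently of $M$. Take the second inequality of Lemma~\ref{L:split} along $\gamma_M$, divide by $M$, and let $M\to\infty$. By \eqref{E:M} we get $z(u_2)\ge z(u)+\eps/p$. This proves the claim.

Next, suppose that $u'$ has the same initial term as $u$ and a larger order. Apply the claim with $p=p_0=1/\eps$ and $v=u\,u'^{\,p-1}$. It replaces $u'$ by an element with the same two properties and of degree at most
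$$\max\{\deg u,\ \eps\deg u+(1-\eps)\deg u'\}\,.$$
Iterating, we can raise the order with an arbitrarily small increase of the degree.

So if $\nu(\operatorname{in}u)=\infty$, there are elements of degree at most $\deg u+1$, with initial term $\operatorname{in}u$, and of arbitrarily large order. By (b), they lie in a finite-dimensional affine subspace over the complete field $\bar F$ which does not contain $0$. Such a subspace is closed, a contradiction.

Thus $\nu$ is finite. Applying \eqref{E:improve} to an element of maximal order with a given initial term proves \eqref{E:BS}.
\end{proof}

We now choose $z$. Let $Q$ be the real span of the classes $[\phi_l]$ in $(\bar{\mathcal E}^\times/\bar F^\times)\otimes\R$, with any norm, and let $Q^+$ be the cone they generate. The part of $Q^+$ where all $z\in\mathcal D$ are non-negative is a rational polyhedral cone. By Lemma~\ref{L:place} it is zero. Hence there is $\tau>0$ such that for each $q\in Q^+$ some $z\in\mathcal D$ has $z(q)\le-\tau\|q\|$.

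Apply this to $q=\sum(\bar b_l-b_l)[\phi_l]$, which depends on $i$. If $q\ne0$ for almost all $i$, fix a $z\in\mathcal D$ satisfying this inequality for almost all $i$. Otherwise fix $z\in\mathcal D$ with $z(h)<0$.

The multiderivation $\Theta$ satisfies $z(\Theta(v_0,\dots,v_m))\ge\sum z(v_j)-z(\omega)$. It therefore induces $\partial_t\wedge(\operatorname{in}\omega)^{-1}$ on $\gr_z\cA$, and this preserves $\Lambda$ by (c). The fraction field of $\gr_z\cA$ is $\kappa(z)(\zeta)$, of transcendence degree $m$ over $\bar F$.

By Lemma~\ref{L:gr}, we can apply Lemma~\ref{L:DVR} with $\mathbf k={}^*K$, a homogeneous transcendence basis $u_1,\dots,u_m$, and $\Delta_0=J_0$. The map $\iota$ is $\bar F$-linear by continuity, so $\kappa$ has transcendence degree at most $m$. Hence this degree is exactly $m$, and $\iota$ is injective. We obtain an embedding $\iota\colon\kappa(z)(\zeta)\to\bar H(t^{1/e})$ with
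$$\ord\iota^*(\operatorname{in}\omega)\le-1+1/e\,,\qquad\ord\iota(\operatorname{in}\phi_l)\ge0\,.$$

Fix a large $M$, and let $\gamma'$ be the $g^e$-arc obtained from $\gamma_M$ by replacing $t$ with $t^e$. Put $U=\sum(\bar b_l-b_l)\ord\iota_M(\phi_l)$. By \eqref{E:M}, Lemma~\ref{L:transfer} and $A(z)=0$,
\begin{equation}\label{E:final}
A_B(\gamma')\le eA_B(\gamma)-e+1+eU\,,\qquad A_{\bar B}(\gamma')\le eA_{\bar B}(\gamma)-e+1\,.
\end{equation}
Since $\ord\phi_l=0$, the function $\ord\iota_M$ is a linear form on $Q$. It differs from $Mz$ by a form independent of $M$, and $U$ is its value at $q$.

If $q\ne0$ for almost all $i$, then $U<0$ once $M$ is large enough, uniformly in $i$. As $A_B(\gamma)\le1$, this gives $A_B(\gamma')<A_B(\gamma)$, which is impossible.

If $q=0$ for almost all $i$, then $U=0$ and $A_B(\gamma')\le A_B(\gamma)$. For $e>1$, the inequalities \eqref{E:strict} and \eqref{E:final} would give $A_{\bar B}(\gamma')<A_{\bar B}(\gamma)$, against the choice of $\gamma$. So $e=1$ and $A_{\bar B}(\gamma')\le A_{\bar B}(\gamma)$. The arcs $\gamma'$ and $\gamma$ have the same first $d$ coordinates, so $\rho_p(\gamma')\le\rho_p$ for $p\le d$. Finally, $z(h)<0$ gives
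$$\rho_{d+1}(\gamma')\le\rho_d+\ord_{\gamma'}(x_{d+1}-c_{d+1})=\rho_{d+1}+\ord\iota_M(h)<\rho_{d+1}\,.$$
This contradicts the minimality of \eqref{E:lex}. Theorems~\ref{T:mld} and~\ref{T:ACC} are proved.

\end{document}
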